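\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\title[Freedom and hyperbolicity for products of groups]{Theorems on freedom and hyperbolicity for products of right-orderable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section*{Introduction}
\noindent By the Freiheitssatz of Magnus \cite{Mg}, a cyclically reduced relator has no nontrivial consequence that omits one of its letters. Brodski\u\i\ \cite{Br}, Howie \cite{Hw} and Short \cite{Sh} carried this over to free products of locally indicable groups. Krasnikov \cite{Kr} obtained a version modulo the terms of a polynilpotent series, under an orderability hypothesis. Chen and Lodha \cite[Theorem~B]{CL} proved that if $A$, $B$ are right-orderable and $r\in A*B$ is not conjugate into $A$, then $A$ embeds in the quotient of $A*B$ by $r$.

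These theorems say what survives a relation, but not how it sits in the quotient. If the relator is a proper power, the quotient is hyperbolic relative to the factors: see Duncan and Howie \cite{DH} for locally indicable factors, and Gonz\'alez, Mittal and Wood \cite{GMW} for right-orderable ones. For other relators this can fail even in a free group. There Louder and Wilton \cite{LW1} conjectured that a single two-generator one-relator subgroup accounts for the whole failure. We prove this, and we do so for arbitrary countable right-orderable factors.

Call an element or a subgroup of $F=A_1*\dots*A_n$ \emph{elliptic} if it is conjugate into a factor. A subgroup $K\leqslant F$ has a Kurosh decomposition as a free product of maximal elliptic subgroups of $K$ and non-elliptic infinite cyclic groups. The number of nontrivial terms is its \emph{rank} $\kappa(K)$. We write $r^K$ for the normal closure of $r$ in $K$.

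\begin{theorem}\label{main}
Let $F$ be the free product of nontrivial countable right-orderable groups $A_1,\dots,A_n$, let $r\in F$ be neither elliptic nor a proper power, and put $R=r^F$, $G=F/R$. There are a subgroup $H\leqslant F$ of rank at most $2$ containing $r$ and a set $J\subseteq\{1,\dots,n\}$, $|J|\geqslant n-2$, such that
\begin{enumerate}
\item $H\cap R=r^H$, so that $P=H/r^H$ is a subgroup of $G$;
\item $H$ contains a conjugate of $A_i$ for each $i\notin J$;
\item $G$ is hyperbolic relative to $P$ and the groups $A_i$ $(i\in J)$.
\end{enumerate}
\end{theorem}

\noindent Thus a one-relator product of any number of factors is hyperbolic relative to a one-relator product of at most two groups and the remaining factors. The theorem has content for $n>2$.

\begin{corollary}\label{c1}
If, in addition, $\langle r\rangle$ is a term of some Kurosh decomposition of each subgroup of rank $2$ containing $r$, then $G$ is hyperbolic relative to $A_1,\dots,A_n$.
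\end{corollary}

\begin{corollary}\label{c2}
Let $F$ be a free group of finite rank and let $1\neq r\in F$ not be a proper power. If $H$ is maximal among the two-generator subgroups containing $r$ as an imprimitive element, then $F/r^F$ is hyperbolic relative to $H/r^H$. If $r$ is imprimitive in no two-generator subgroup, then $F/r^F$ is hyperbolic.
\end{corollary}

\noindent The first assertion of Corollary~\ref{c2} is the conjecture of Louder and Wilton; we know of no earlier proof. The second is a theorem of Linton \cite{Li}, which we recover without using hierarchies. A different criterion for hyperbolicity of a one-relator group, the absence of Baumslag--Solitar subgroups, is the subject of the preprint \cite{OA}, which we do not use.

For several relations, Romanovski\u\i\ \cite{Rm} showed that some $n-m$ of the generators of a group with $n$ generators and $m<n$ relators remain free. For right-orderable factors and arbitrary relators even the nontriviality of such a quotient is a question of \cite{CL}, and we do not settle it. Theorem~\ref{main} does allow any number of further relations in $n-2$ of the factors, provided that they are deep enough. The new factors need not be orderable or torsion-free.

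\begin{theorem}\label{fill}
In the notation of Theorem~\ref{main} there is a finite set $S\subset F\setminus\{1\}$ with the following property. Let $N_i$ be normal subgroups of $A_i$ disjoint from $S$, with $N_i=1$ for $i\notin J$, and let $\bar G$ be the quotient of $A_1/N_1*\dots*A_n/N_n$ by the image of $r$. Then $P$ and all the groups $A_i/N_i$ embed in $\bar G$, and $\bar G$ is hyperbolic relative to $P$ and the $A_i/N_i$ $(i\in J)$.
\end{theorem}

\noindent The central estimate (Lemma~\ref{rank}) adapts the proof of the dependent subgroups theorem of \cite{LW1}, including its filtration by an order and its up-down lemma. We have to allow infinite vertex groups, for which we count edges of an invariant forest in the spirit of Mineyev \cite{Mi}, and boundary components lying in $H$. Linear programming on pieces of diagrams goes back to Calegari \cite{Ca} and was applied to one-relator groups in \cite{LW2}. To apply it to discs, we let $H$ absorb the flat diagrams even when $r$ is primitive in $H$.

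\section{Some properties of subgroups of free products}
\noindent From now on $F$, $r$, $R$, $G$ are as in Theorem~\ref{main}, and $r$ is cyclically reduced. The group $F$ is torsion-free. Free products of right-orderable groups are right-orderable, so the theorem of Chen and Lodha gives
\begin{equation}\label{emb}
R\cap A_i=1\qquad(i=1,\dots,n).
\end{equation}
Let $T$ be the tree with vertices $g$ and $gA_i$ $(g\in F)$, in which $g$ is joined to each $gA_i$. The group $F$ acts on $T$ without inversions, and freely on the edges. Let $o$ be the vertex $1$, let $T_r\ni o$ be the axis of $r$, and let $|r|$ be the translation length of $r$. A non-elliptic subgroup $K$ of finite rank has a unique minimal invariant subtree $T_K$, and $T_K/K$ is finite. Vertices and edges are both called \emph{cells}.

For a set $X$ with a group action, $\|X\|$ denotes the number of orbits with trivial stabilizers. For a graph $Y$ with finitely many orbits of cells put
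\[
\chi(Y)=\|\text{vertices of }Y\|-\|\text{edges of }Y\|.
\]
In (b) and (c) below, a subgroup $K\leqslant F$ acts on a graph $Y$ with finitely many orbits, and $Y$ has an equivariant morphism to $T$.

(a) \emph{A subgroup generated by $k$ subgroups, each cyclic or elliptic, has rank at most $k$.} Indeed, kill the terms of a Kurosh decomposition that contain conjugates of the given elliptic subgroups, and apply Grushko's theorem.

(b) \emph{If $Y$ is connected, then $\kappa(K)\leqslant1-\chi(Y)$, with equality if $Y$ is a subtree of $T$.} This follows from (a) and Bass--Serre theory: $K$ is generated by one stabilizer for each vertex of $Y/K$ and one element for each edge outside a spanning tree.

(c) \emph{If $Y'\subseteq Y$ is an invariant subgraph and all vertices outside $Y'$ have valence at least $2$, then $\chi(Y)\leqslant\chi(Y')$. The inequality is strict if some edge outside $Y'$ has an end in $Y'$.} To see this, count orbits of half-edges outside $Y'$.

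For $K=\langle r\rangle$ the next lemma is essentially \cite[Theorem~F]{CL}. Its last step is the Burns--Hale argument, in the relative form used in \cite{ADS}.

\begin{lemma}\label{order}
Suppose that $K\leqslant F$ has finite rank and that every subgroup properly containing $K$ has larger rank. Then $F/K$ has an $F$-invariant total order.
\end{lemma}
\begin{proof}
Let $g_1,\dots,g_s\in F\setminus K$ and $L=\langle K,g_1,\dots,g_s\rangle$. We first find an action of $L$ on $\mathbb R$ by increasing homeomorphisms in which $K$ fixes $0$ and $L$ does not.

Suppose that a Kurosh decomposition of $K$ has $p$ elliptic terms and $q$ other terms $\langle h_1\rangle,\dots,\langle h_q\rangle$. Since $\kappa(L)>p+q$, a Kurosh decomposition of $L$ has terms $B_0,\dots,B_q$ containing no $L$-conjugate of an elliptic term of $K$. Each $B_j$ is a nontrivial countable right-orderable group, so it has an action on $\mathbb R$ that is trivial outside $(-1,1)$ and does not fix $0$. For $z=(z_0,\dots,z_q)$ in the unit sphere $S^q$ define an action $\rho_z$ of $L$ by
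\[
\rho_z(b)(x)=z_j\,b(x/z_j)\qquad(b\in B_j,\ z_j\neq0),
\]
letting all other terms act trivially. This depends continuously on $z$, and $\rho_{-z}(g)(x)=-\rho_z(g)(-x)$. By the Borsuk--Ulam theorem the odd map $z\mapsto(\rho_z(h_1)(0),\dots,\rho_z(h_q)(0))$ has a zero, which gives the required action.

Next we show by induction on $s$ that there are signs $\epsilon_j$ for which the semigroup generated by the sets $Kg_j^{\epsilon_j}K$ misses $K$. For those $g_j$ that move $0$, choose $\epsilon_j$ so that $g_j^{\epsilon_j}(0)>0$. For the others use the induction hypothesis. A product involving a generator of the first kind sends $0$ to a positive number, so it is not in $K$.

By compactness, signs can be chosen for all $g\notin K$ at once. The resulting semigroup $\Pi$ satisfies $K\Pi K=\Pi$ and $F=\Pi\sqcup K\sqcup\Pi^{-1}$. Put $fK<gK$ if $f^{-1}g\in\Pi$.
\end{proof}

\noindent Say that $r$ is \emph{doubled} in a subgroup $K\ni r$ if every edge of $T_r$ lies on $gT_r$ for some $g\in K\setminus\langle r\rangle$. This property passes to larger subgroups. It implies $\kappa(K)\geqslant2$, because $\langle r\rangle$ is the only subgroup of rank $1$ containing $r$. A \emph{core} is a subgroup that is maximal among the subgroups of rank $2$ in which $r$ is doubled. Every subgroup properly containing a core has rank greater than $2$. So Lemma~\ref{order} applies to $\langle r\rangle$ and to every core.

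\begin{lemma}\label{core}
Every subgroup of rank $2$ in which $r$ is doubled lies in a core. If $H$ is a core, then each edge of $T_H$ lies on $hT_r$ for at least two cosets $h\langle r\rangle\subset H$, and the elliptic terms of a Kurosh decomposition of $H$ are conjugates of distinct factors $A_i$.
\end{lemma}
\begin{proof}
Let $r$ be doubled in $K$, $\kappa(K)=2$. Then $r$ is also doubled in the stabilizer in $K$ of the component of $KT_r$ containing $T_r$. By (b), $\chi(KT_r)\leqslant-1=\chi(T_K)$. Since $T_K$ is connected and has no vertices of valence $1$, (c) gives $T_K=KT_r$. The assertion about edges follows.

Among the subgroups of rank $2$ containing the given one, choose $K$ so that $T_K/K$ has the least number of cells. If $K\leqslant K'$ and $\kappa(K')=2$, then $T_K/K\to T_{K'}/K'$ is onto, since both graphs are images of $T_r$. Hence it is an isomorphism. As $\chi(T_K)=\chi(T_{K'})$, the same vertices carry nontrivial groups in both quotients. Thus $K'$ is generated by $K$ and the $K'$-stabilizers of these vertices. It follows that $K'\leqslant H$, where $H$ is generated by $K$ and the conjugates of factors containing its elliptic terms. By (a), $\kappa(H)=2$, so $H$ is a core.

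By (a) and maximality, the elliptic terms of any core $H$ are whole conjugates of factors. If $H=B*gBg^{-1}$ with $B$ elliptic, then maximality gives $H=\langle B,g\rangle$, which is impossible because distinct free factors are not conjugate.
\end{proof}

\noindent We also need a counting lemma. Let a torsion-free group $B$ act on a set $X$ and, preserving the order, on a totally ordered set $\Lambda$. Let $X_\lambda$ $(\lambda\in\Lambda)$ be nonempty subsets of $X$ with $bX_\lambda=X_{b\lambda}$. Suppose that $X$ and $\{(x,\lambda)\mid x\in X_\lambda\}$ have finitely many orbits. Let $\sim$ be the least equivalence relation on $X$ that identifies the elements of each $X_\mu$ with one another. Define $\sim_\lambda$ in the same way, using only $\mu<\lambda$. Put $W=X/{\sim}$, $C_\lambda=X_\lambda/{\sim_\lambda}$ and $C=\bigsqcup_\lambda C_\lambda$.

\begin{lemma}\label{count}
$\|X\|+\|\Lambda\|\leqslant\|W\|+\|C\|$, with equality if $B=1$.
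\end{lemma}
\begin{proof}
If $B=1$, perform the identifications in increasing order: step $\lambda$ reduces the number of classes by $|C_\lambda|-1$.

In general, choose equivariantly an element of each class $c\in C_\lambda$ that has trivial stabilizer as a point of $C$, and join this element to $\lambda$ by an edge. This gives a graph $Y$ on $X\sqcup\Lambda$ with $\chi(Y)=\|X\|+\|\Lambda\|-\|C\|$. A component of $Y/B$ contributes at most $1$ to $\chi(Y)$. It contributes $1$ only if it lifts to a finite tree $Z$ all of whose vertices have trivial stabilizers. It suffices to show that $Z\cap X$ is then a whole $\sim$-class, since such a class has trivial stabilizer and determines $Z$.

The set $Z\cap X$ is nonempty and lies in one class. Only finitely many $X_\lambda$ meet $Z$. Suppose that one of them is not contained in $Z$, and take the least such $\lambda$. Then $Z\cap X$ is a union of $\sim_\lambda$-classes, so some $c\in C_\lambda$ lies in $Z$. Its stabilizer is finite, hence trivial, so an element of $c$ is joined to $\lambda$, and $\lambda\in Z$. Therefore $\lambda$ has trivial stabilizer, and every class in $C_\lambda$ has an element in $Z$. This gives $X_\lambda\subseteq Z$, a contradiction.
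\end{proof}

\section{Products of groups with one defining relation}
\noindent Let $H$ be either $\langle r\rangle$ or a core. We call the cosets $\alpha=g\langle r\rangle$ \emph{axes} and the cosets $\eta=gH$ \emph{sheets}, and put $T_\alpha=gT_r$, $T_\eta=gT_H$. The \emph{labels} are the axes and, if $H$ is a core, also the sheets. Each label lies in one sheet. A pair of labels is \emph{mixed} if they lie in different sheets. It is \emph{admissible} if it is mixed or consists of two distinct axes.

A \emph{diagram} is an $F$-graph $D$, with finitely many orbits and no isolated vertices, together with an equivariant morphism to $T$ and an equivariant family of labelled \emph{lines}. A line with label $\lambda$ is an unoriented bi-infinite path in $D$ that maps injectively into $T_\lambda$. We require that every edge lie on at most two lines, and that the labels of two lines with a common edge form an admissible pair. If this pair is mixed, the edge is called \emph{mixed}. A diagram is \emph{closed} if every edge lies on two lines. Put
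\[
\sigma(D)=\chi(D)+d,
\]
where $d$ is the number of lines with label $\langle r\rangle$.

Here is the basic example. Let $p$ be a path in $T$ from a vertex $x\in Fo$ to $vx$, where $v\in R$. Let $N$ be the least number of conjugates of $r^{\pm1}$ with product $v$. Van Kampen's lemma for free products (cf.\ \cite[V.9]{LS}) gives a finite connected plane graph $\Gamma$ with $N$ bounded faces, a homomorphism $\pi_1\Gamma\to R$, called the holonomy, and an equivariant morphism from the universal cover $\widetilde\Gamma$ to $T$. The outer boundary lifts to $p$ and has holonomy $v$. The boundary of each bounded face lifts to a fundamental segment of some $gT_r$ and has holonomy $gr^{\pm1}g^{-1}$. (The graph $\Gamma$ is dual to the preimage of the midpoints of edges in a disc with $N$ holes. A loop disjoint from this preimage has elliptic, hence trivial, holonomy by \eqref{emb}, so by minimality it encloses no holes.)

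We call $\Gamma$ a \emph{filling} of $p$. The lifts of the bounded faces are lines in $D(\Gamma)=F\times_{\pi_1\Gamma}\widetilde\Gamma$, labelled by axes. Two such lines with a common edge have different labels, since otherwise they would come from two faces that cancel. So $D(\Gamma)$ is a diagram, and $\sigma(D(\Gamma))=1$ by Euler's formula.

To a diagram $D$ we attach an $F$-graph $W$ over $T$ as follows. If $H=\langle r\rangle$, put $D^+=D$. If $H$ is a core, let $D^+$ be the disjoint union of $D$ and copies $\widehat T_\eta$ of all the trees $T_\eta$, $\eta\in F/H$. For a label $\lambda$ in the sheet $\eta$, let $D_\lambda\subseteq D^+$ consist of the lines labelled $\lambda$ and, if $H$ is a core, the copy of $T_\lambda$ in $\widehat T_\eta$. Then $W$ is obtained from $D^+$ by identifying any two cells that lie over the same cell of $T$ and belong to the same $D_\lambda$.

\begin{lemma}\label{rank}
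Let $D$ be a diagram, let $e$ be an edge of $T_r$, and let $s$ be the number of edges of $D$ over $e$ that lie on exactly one line. Suppose that $d\geqslant1$ if $H=\langle r\rangle$, and that $D$ is closed if $H$ is a core. Then $\chi(W)\geqslant\sigma(D)-1-s$.
\end{lemma}
\begin{proof}
By Lemma~\ref{order} the sheets have an invariant order, and so do the axes. Order the labels by comparing their sheets first. Within a sheet $\eta$ use the order of the axes and, if $H$ is a core, put $\eta$ last. Either of the two orders may be reversed, and $W$ does not depend on this choice.

For a cell $x$ of $T$, apply Lemma~\ref{count} to the stabilizer of $x$, the set $X$ of cells of $D^+$ over $x$, and the subsets $X\cap D_\lambda$ with $x\in T_\lambda$. Equivalent edges have equivalent ends. So for each $\lambda$ the $\sim_\lambda$-classes form a quotient graph of $D_\lambda$, which we denote by $C_\lambda$. Adding the inequalities for the vertices of $T/F$ and subtracting the equalities for its edges, we get
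\begin{equation}\label{sum}
\chi(W)\geqslant\chi(D^+)+\sum_{\lambda\in\{\langle r\rangle,H\}}\bigl(\chi(T_\lambda)-\chi(C_\lambda)\bigr),
\end{equation}
where each summand is computed for the stabilizer of $\lambda$. If $H$ is a core, then $C_H$ is the union of a copy of $T_H$ and some embedded lines, so its summand is nonnegative by (c).

For an axis $\alpha$, the graph $D_\alpha$ is a union of $d^+$ lines over $T_\alpha$, where $d^+=d+1$ if $H$ is a core and $d^+=d$ otherwise. In both cases $\chi(D^+)+d^+=\sigma(D)$, by (b). Let $c_\alpha(x)$ be the number of cells of $C_\alpha$ over $x$. The value of $c_\alpha$ at a vertex is at most its value at either adjacent edge. Summing over a period of $T_\alpha$, and using $\chi(T_\alpha)=0$, gives
\[
\chi(T_\alpha)-\chi(C_\alpha)\geqslant\max c_\alpha-\min c_\alpha,
\]
the extrema being taken over edges. These extrema are the same for all axes. By Lemma~\ref{core}, the least label $\lambda$ with $e\in T_\lambda$ is an axis. For this axis $\sim_\lambda$ is trivial over $e$, and its $d^+$ lines have no common edges. Hence $\max c_\alpha=d^+$. In view of \eqref{sum}, it remains to choose the orders so that $c_\alpha(e)\leqslant1+s$ for some axis $\alpha$ through $e$.

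Consider the finite graph whose vertices are the sheets $\eta$ with $e\in T_\eta$ and whose edges are the mixed edges of $D$ over $e$. If it has an isolated vertex, call this vertex $\eta$. Otherwise take an end block $\Theta$ of one of its components. It has at least two vertices, of which at most one is a cut vertex of the component. After reversing the order of sheets if necessary, the greatest vertex $\eta$ of $\Theta$ is not a cut vertex. Then all edges at $\eta$ lead into the connected graph $\Theta-\eta$, whose vertices are smaller than $\eta$. The identifications belonging to the labels of one sheet make all their edges over $e$ equivalent. So in either case:
\begin{quote}
$(*)$ for every axis $\alpha$ in $\eta$ through $e$, all mixed edges over $e$ that are incident to $\eta$ are $\sim_\alpha$-equivalent.
\end{quote}
If $H=\langle r\rangle$, take $\alpha=\eta$; then $(*)$ gives $c_\alpha(e)\leqslant1+s$.

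Let $H$ be a core, and let $\alpha'$ and $\alpha$ be the first and the last axis in $\eta$ through $e$. They are distinct by Lemma~\ref{core}. Reversing the order of axes interchanges them, so we may assume that if $D_\alpha$ has a mixed edge over $e$, then so does $D_{\alpha'}$. Let $\hat e$ be the edge of $\widehat T_\eta$ over $e$. A non-mixed edge of $D\cap D_\alpha$ over $e$ lies on a line labelled by an earlier axis in $\eta$, and so is $\sim_\alpha$-equivalent to $\hat e$. By $(*)$, a mixed one is $\sim_\alpha$-equivalent to an edge of $D_{\alpha'}$, and hence again to $\hat e$. Thus $c_\alpha(e)=1$.
\end{proof}

\noindent A first consequence is a quantitative theorem on freedom. For $k=0$ it forces $L=\langle r\rangle$ and hence $v=1$, which is the Freiheitssatz.

\begin{theorem}\label{quant}
Suppose that $r$ has a syllable in $A_i$ and that $v\in R$ has $k$ syllables in $A_i$. Then $v$ is conjugate to an element of $r^L$ for some subgroup $L\ni r$ of rank at most $2k+1$.
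\end{theorem}
\begin{proof}
Let $v\neq1$, take $H=\langle r\rangle$, and let $\Gamma$ fill the geodesic from $o$ to $vo$. Apply Lemma~\ref{rank} to $D(\Gamma)$ and an edge $e$ incident to a coset of $A_i$. Then $s\leqslant2k$, so $\chi(W)\geqslant-2k$. Let $W_0$ be the component of $W$ containing the lines labelled $\langle r\rangle$, and let $L$ be its stabilizer. Since $W/F$ is connected, $\kappa(L)\leqslant2k+1$ by (b). After conjugating $v$, the tree $\widetilde\Gamma$ maps into $W_0$. The labels of its lines are then cosets $g\langle r\rangle$ with $g\in L$, so $v\in r^L$.
\end{proof}

\noindent For the rest of the paper, \emph{$H$ is any core if a core exists, and $H=\langle r\rangle$ otherwise}. Let $J$ be the set of those $i$ for which $H$ contains no conjugate of $A_i$. Then $|J|\geqslant n-2$.

\begin{proposition}\label{closed}
If $D$ is a closed diagram, then $\sigma(D)\leqslant0$. If $D$ also has a mixed edge, then $\sigma(D)<0$.
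\end{proposition}
\begin{proof}
Let $D\neq\emptyset$. The graph $W$ is a union of copies of the trees $T_\eta$, one for each sheet $\eta$. Let $L\geqslant H$ be the stabilizer of the component containing the copy of $T_H$. By (b) and Lemma~\ref{rank},
\[
\kappa(L)\leqslant1-\chi(W)\leqslant2-\sigma(D).
\]
If the labels at a mixed edge lie in the sheets $H$ and $gH$, then the corresponding copies meet in $W$, so $g\in L\setminus H$.

Suppose that $H$ is a core. Then $\kappa(L)\geqslant2$. If there is a mixed edge, then $L\neq H$ and $\kappa(L)\geqslant3$. Suppose that there is no core. Then every edge of $D$ is mixed, so $r$ is doubled in $L$, and $\kappa(L)\geqslant3$ by Lemma~\ref{core}.
\end{proof}

\begin{proposition}\label{embed}
$H\cap R=r^H$.
\end{proposition}
\begin{proof}
We may assume that $H$ is a core. If the assertion fails, choose $v\in(H\cap R)\setminus r^H$ to be a product of as few conjugates of $r^{\pm1}$ as possible. By \eqref{emb} it is not elliptic. Let $\Gamma$ fill a fundamental segment of its axis, which lies in $T_H$. Add to $D(\Gamma)$ the lifts of the outer boundary, labelled by sheets.

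We claim that the two labels at each edge are admissible. If an edge has a sheet on one side and an axis of that sheet on the other, deleting it removes a face and multiplies $v$ by an element of $r^H$. This contradicts the choice of $v$. If an edge has the same sheet on both sides, it is a bridge, and deleting it expresses $v$ as a product of two elements of $H\cap R$. Each of the two parts contains a face, since the boundary does not backtrack. By minimality both elements lie in $r^H$, again a contradiction.

So we have a closed diagram with $\sigma=1$, contrary to Proposition~\ref{closed}.
\end{proof}

\noindent Next we turn Proposition~\ref{closed} into a local inequality. A \emph{triple} $t=(e,\lambda,\mu)$ consists of an oriented edge $e$ of $T$ and an admissible pair of labels whose trees contain $e$. We think of $\lambda$ and $\mu$ as lying to the left and to the right of $e$. The \emph{reverse} of $t$ is $\bar t=(\bar e,\mu,\lambda)$. A triple $(e',\lambda',\mu')$ \emph{follows} $t$ if $\lambda'=\mu$ and $e'$, $e$ are distinct edges with the same origin. The group $F$ acts freely on the triples. The orbits are called \emph{types}; there are finitely many, and none is its own reverse. Put
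\[
\omega(t)=\begin{cases}1/|r|-1/2&\text{if $\lambda$ is an axis,}\\-1/2&\text{otherwise,}\end{cases}
\qquad
\beta(t)=\begin{cases}1&\text{if $(\lambda,\mu)$ is mixed,}\\0&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{weights}
There are numbers $\varepsilon>0$, $M\geqslant0$ and a function $\theta$ on types, $\theta(\bar t)=-\theta(t)$, such that $\varphi=\omega+\varepsilon\beta+\theta$ has the following property. If each of the triples $t_2,\dots,t_k$ follows its predecessor in $t_1,\dots,t_k$, then $\sum_j\varphi(t_j)\leqslant M$. If moreover $t_1$ follows $t_k$, then $\sum_j\varphi(t_j)\leqslant-1$.
\end{lemma}
\begin{proof}
The relation ``follows'' defines a finite directed graph $\Delta$ on the types. A closed walk in $\Delta$ lifts to a sequence of triples $t_0,\dots,t_k$, each following the previous one, with $t_k=gt_0$. The element $g$ fixes their common origin. Call the walk \emph{exact} if it has a lift with $g=1$.

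Record a closed walk by the vector of multiplicities with which it uses the arcs of $\Delta$. By Dickson's lemma, the vectors of exact walks have finitely many minimal elements in the coordinatewise order. Form a finite list $\gamma_1,\dots,\gamma_m$ consisting of one exact walk for each minimal vector, with weight $a_j=1$, and of all simple cycles of $\Delta$, with weight $a_j=0$. Fix a lift of each, with $g=1$ when $a_j=1$. A nonnegative integer circulation is a sum of simple cycles. Hence the vector of any closed walk is a sum of vectors from the list, and for an exact walk one summand can be taken of weight $1$. For a function $\psi$ on types, let $\psi(\gamma)$ denote its sum over the closed walk $\gamma$.

Let $\mathcal C$ be the rational polyhedral cone of those $x\in\mathbb R_{\geqslant0}^m$ for which every type occurs in $\sum x_j\gamma_j$ as often as its reverse. An integer point $x\in\mathcal C$ gives a closed diagram $D$ as follows. Take $x_j$ copies of $\gamma_j$. For each copy, with lift $t_0,\dots,t_k=gt_0$, take an orbit of vertices $F/\langle g\rangle$ and half-edges $(f,i)$, where $f\in F$ and $0\leqslant i<k$. The half-edge $(f,i)$ is attached at $f\langle g\rangle$ and carries the triple $ft_i$. Its \emph{successor} is $(f,i+1)$, where $(f,k)$ means $(fg,0)$. Since $x\in\mathcal C$, the half-edges can be joined in pairs $h,\bar h$ carrying reverse triples, equivariantly. The rule that sends $h$ to the successor of $\bar h$ preserves the left label and never backtracks in $T$. Its orbits are the lines of $D$, and each edge lies on two of them.

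Exactly $d|r|$ orbits of half-edges have an axis as their left label, and at least $\sum x_ja_j$ orbits of vertices have trivial stabilizers. Therefore
\[
\sum_jx_j\bigl(a_j+\omega(\gamma_j)\bigr)\leqslant\sigma(D).
\]
By Proposition~\ref{closed} the left side is nonpositive, and it is negative if $\sum x_j\beta(\gamma_j)>0$. The cone $\mathcal C$ is generated by finitely many integer points. So for some $\varepsilon>0$ the linear form $\sum x_j(a_j+\omega(\gamma_j)+\varepsilon\beta(\gamma_j))$ is nonpositive on $\mathcal C$. By Farkas's lemma, all its coefficients can be made nonpositive by adding a linear combination of the equations of $\mathcal C$. In other words, there is $\theta$ with $\theta(\bar t)=-\theta(t)$ and $\varphi(\gamma_j)\leqslant-a_j$ for all $j$.

Thus $\varphi(\gamma)\leqslant0$ for every closed walk, and $\varphi(\gamma)\leqslant-1$ for every exact one. Any walk is reduced to a walk without repeated types by deleting closed subwalks, so we may take for $M$ the sum of $|\varphi|$ over all types.
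\end{proof}

\noindent We use Osin's definition of relative hyperbolicity \cite{Os1}. A group $G$ is hyperbolic relative to subgroups $P_1,\dots,P_q$ if it is the quotient of $P_1*\dots*P_q*F(X)$, with $X$ finite, by finitely many relators, and the following holds. Every word of length $\ell$ in $X^{\pm1}\cup P_1\cup\dots\cup P_q$ that is trivial in $G$ has \emph{area} $O(\ell)$, that is, it is a product of $O(\ell)$ conjugates of these relators and their inverses. The implied constants below depend only on $F$, $r$, $H$ and the chosen presentation.

\begin{proposition}\label{hyp}
The group $G$ is hyperbolic relative to $P=H/r^H$ and the groups $A_i$ $(i\in J)$.
\end{proposition}
\begin{proof}
These groups embed in $G$ by \eqref{emb} and Proposition~\ref{embed}. Suppose first that $H$ is a core.

\emph{The presentation.} By Lemma~\ref{core}, $H=B_1*B_2$, where each $B_s$ is either a non-elliptic group $\langle y_s\rangle$ or a conjugate $y_sA_{i_s}y_s^{-1}$, and the indices $i_s$ are distinct. Take a letter $x_s$ for each term of the second kind, and let $E$ be the free product of $H$, the $A_i$ $(i\in J)$ and the free group on these letters. Define $\iota\colon F\to E$ to be the identity on $A_i$ for $i\in J$, and put $\iota(a)=x_s^{-1}(y_say_s^{-1})x_s$ for $a\in A_{i_s}$, the middle element being taken in the factor $H$. We take two relators: $\iota(y_s)y_s^{-1}$ for a term of the first kind and $\iota(y_s)x_s^{-1}$ for a term of the second. The natural map $E\to F$, $x_s\mapsto y_s$, kills both.

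By the normal form for the action on $T_H$, each $h\in H$ is a product of $O(\operatorname{dist}(o,ho))$ elements of elliptic terms and generators $y_s^{\pm1}$ of non-elliptic ones. For each of these, at most two relators are needed to pass to its image under $\iota$. Hence
\begin{equation}\label{convert}
\iota(h)h^{-1}\text{ has area }O(\operatorname{dist}(o,ho)).
\end{equation}
Replace the factor $H$ of $E$ by $P$. We shall show that every word
\[
u=p_1f_1\cdots p_\ell f_\ell
\]
that is trivial in $G$ has area at most $C\ell$, for a constant $C$. Here $p_j\in P$, and $f_j$ is a letter $x_s^{\pm1}$ or an element of some $A_i$, $i\in J$. This will also show that we have a presentation of $G$.

We argue by induction on $\ell$; the case $\ell=0$ of a single letter from $P$ is trivial. Suppose that a subword $f_jp_{j+1}\cdots f_{k-1}$ with $j<k\leqslant\ell$ represents an element of $P$. Then $u$ is a product of conjugates of two shorter words of the same form, trivial in $G$, which have $\ell$ letters $f$ between them. So we may assume that there is no such subword, and it suffices to bound the area by $O(\ell)$ directly.

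\emph{The filling.} Regard the $f_j$ as elements of $F$. Choose preimages $h_j\in H$ of the $p_j$ so that $v=h_1f_1\cdots h_\ell f_\ell$ is a product of the least possible number $N$ of conjugates of $r^{\pm1}$. Put $g_j=h_1f_1\cdots h_{j-1}f_{j-1}$. Let $\Gamma$ fill the path made up of the \emph{long} geodesic segments $[g_jo,g_jh_jo]$ and the \emph{short} ones $[g_jh_jo,g_{j+1}o]$. The $j$th long segment lies in $g_jT_H$, and we label it by $g_jH$. The short segments have total length $O(\ell)$.

Call an edge of $\Gamma$ \emph{ordinary} if neither of its sides lies on a short segment. The two labels at a lift of an ordinary edge are admissible. Indeed, we already know this for two axes, and the remaining possibilities are excluded as follows.
\begin{itemize}
\item If one side lies on the $j$th long segment and the other on a face with axis in the same sheet, deleting the edge multiplies $h_j$ by an element of $r^H$ and decreases $N$.
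\item If both sides lie on the $j$th long segment and carry the same sheet, the edge is a bridge. The part of $\Gamma$ beyond it contains a face, because the segment is geodesic. Removing this part multiplies $h_j$ by an element of $H\cap R$ and decreases $N$.
\item If the sides lie on long segments $j<k$ and carry the same sheet, then $g_j^{-1}g_k\in HR$, since all holonomies lie in $R$. Then $f_jp_{j+1}\cdots f_{k-1}$ represents an element of $P$.
\end{itemize}
So every half of an ordinary edge has a type.

\emph{The mixed edges.} Let $\Gamma$ have $n_0$ vertices and $n_1$ edges, of which $b$ are ordinary and mixed. Call a corner of $\Gamma$ \emph{exceptional} if it is next to a non-ordinary edge or is a junction of two boundary segments. The number $q$ of exceptional corners is $O(\ell)$. At every other corner, going clockwise round a lift of the vertex, one triple follows the other.

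Sum $\varphi$ over the halves of all ordinary edges. By Lemma~\ref{weights}, a vertex without exceptional corners contributes at most $-1$, and a vertex with $k>0$ of them contributes at most $kM$. On the other hand, the terms $\theta$ cancel in pairs. The terms $\omega$ add up to at least $N-n_1=1-n_0$, because each bounded face has $|r|$ sides and a non-ordinary edge has at most one side on a bounded face. Thus
\[
1-n_0+2\varepsilon b\leqslant-n_0+(M+1)q,
\]
and therefore
\begin{equation}\label{linear}
b=O(\ell).
\end{equation}
All ordinary edges on the outer boundary are mixed, so the long segments also have total length $O(\ell)$. By \eqref{convert}, $O(\ell)$ relators transform $u$ into $\iota(v)$.

\emph{The area.} Delete from $\Gamma$ the ordinary edges that are not mixed, and let $\Gamma'$ be the component containing the outer boundary. By \eqref{linear} it has $O(\ell)$ edges. The element $v$ is a product of conjugates of the holonomies of the bounded faces of $\Gamma'$. In passing from one edge of such a face to the next we cross only deleted edges, and across these the sheet does not change. Hence the boundary of the face lifts into the tree of a single sheet, and its holonomy stabilizes that sheet. Since $T_H/H$ is finite, the holonomy of a face of perimeter $k$ is conjugate to some $h\in H\cap R$ with $\operatorname{dist}(o,ho)=O(k)$. This $h$ is trivial in $P$ by Proposition~\ref{embed}, so $\iota(h)$ has area $O(k)$ by \eqref{convert}. The perimeters add up to $O(\ell)$. Thus $\iota(v)$, and with it $u$, has area $O(\ell)$.

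Suppose now that there is no core, so that $P=1$ and $J=\{1,\dots,n\}$. We use the presentation with the single relator $r$. A word of length $\ell$ in the factors that represents an element of $R$ gives a path of $\ell$ short segments, each of length $2$. The proof of \eqref{linear} applies to its filling unchanged. All ordinary edges are now mixed, so $N\leqslant n_1\leqslant b+2\ell=O(\ell)$.
\end{proof}

\noindent Propositions \ref{embed} and \ref{hyp} prove Theorem~\ref{main}, with $H$ an arbitrary core whenever a core exists. In the next two proofs we use the fact that a hyperbolic group can be removed from a list of peripheral subgroups \cite[Theorem~2.40]{Os1}.

\begin{proof}[Proof of Corollary~\ref{c1}]
If there is no core, the assertion is Proposition~\ref{hyp}. Otherwise $H$ has a Kurosh decomposition $\langle r\rangle*B$, and $P$ is the image of $B$. If $B$ is elliptic, it is a conjugate of the only factor $A_i$ with $i\notin J$. If it is not, then $J=\{1,\dots,n\}$, and the infinite cyclic group $P$ can be removed.
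\end{proof}

\begin{proof}[Proof of Corollary~\ref{c2}]
Take the $A_i$ infinite cyclic, so that $\kappa$ is the usual rank. If $r$ is elliptic, it is primitive and $G$ is free. Let $r$ be non-elliptic, and let $K$ be maximal among the two-generator subgroups in which $r$ is imprimitive. Then $r$ is doubled in $K$: otherwise the loop $T_r/\langle r\rangle$ would cross some edge of $T_K/K$ exactly once, and $r$ would be primitive in $K$. By Lemma~\ref{core}, $K$ lies in a core. The element $r$ is imprimitive in this core as well, so the core equals $K$, and $G$ is hyperbolic relative to $K/r^K$ and some infinite cyclic groups. The latter can be removed. If $r$ is imprimitive in no two-generator subgroup, then $P$ is cyclic and can be removed too.
\end{proof}

\section{Products of groups with further defining relations}

\begin{proof}[Proof of Theorem~\ref{fill}]
We use Osin's filling theorem \cite[Theorem~1.1]{Os2}, which states the following. If a group is hyperbolic relative to $P_1,\dots,P_q$, then it has a finite set of nontrivial elements such that, for any normal subgroups $M_j$ of $P_j$ avoiding this set, the groups $P_j/M_j$ embed in the quotient by the normal closure of $\bigcup M_j$, and this quotient is hyperbolic relative to them.

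Apply it to $G$ with the peripheral subgroups of Theorem~\ref{main}. Let $S$ consist of the elements of the $A_i$ $(i\in J)$ whose images lie in the finite set it provides. Take the trivial subgroup of $P$ and the subgroups $N_i$ of $A_i$ $(i\in J)$. The quotient is $\bar G$. So $P$ and the $A_i/N_i$ $(i\in J)$ embed in $\bar G$, which is hyperbolic relative to them. Each $A_i$ with $i\notin J$ embeds in $G$ by \eqref{emb} and lies there in a conjugate of $P$. Hence it embeds in $\bar G$ as well.
\end{proof}

\noindent The number $n-2$ in Theorem~\ref{fill} cannot be increased. If $r=a_1a_2$ with $1\neq a_i\in A_i$, then for any $k\geqslant1$ the relation $a_1^k=1$ forces $a_2^k=1$, and conversely. So when the factors are infinite cyclic, neither $A_1$ nor $A_2$ can be filled independently of the other.

\end{document}
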